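\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\epsilon}
\newcommand{\lam}{\lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\defi}{\overset{\operatorname{def}}{=}}
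\newcommand{\fr}[1]{\langle #1\rangle}

\begin{document}
\title[$\theta$-coefficients in cyclotomic towers]{Normal distribution of $\theta$-coefficients in cyclotomic towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $\theta$-coefficients of an elliptic curve along the cyclotomic $\bZ_p$-extension of $\bQ$ are asymptotically normal, with the variance given by the random model of B.~Mazur and K.~Rubin. These coefficients are sums of modular symbols over orbits of the roots of unity of $\bZ_p$, and we show that the summands become independent apart from the symmetry under $-1$. As an application we evaluate the second moment of the twisted central $L$-values over a single Galois orbit of characters.
\end{abstract}

\maketitle

\section{Main results}

\subsection{The main theorem}
Fix a prime $p$ and an integer $N\ge1$, and let $\cS$ be the space of cusp forms of weight two for $\Ga_0(N)$. Throughout, $q\defi p^n$, $L\defi\log q$, and $n\to\infty$. For $x\in\bZ_p$ let $\fr{x}\in\bR/\bZ$ be the class of $a/q$, where $a$ is an integer congruent to $x$ modulo $q$. For $f\in\cS$ and $x\in\bQ/\bZ$ put
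$$
\{x\}_f\defi2\pi i\int_{i\infty}^xf(z)\,dz,\qquad
\sigma^2(f)\defi\frac{16\pi^2}{\operatorname{vol}(\Ga_0(N)\backslash\bH)}\int_{\Ga_0(N)\backslash\bH}|f|^2\,dx\,dy .
$$

\begin{theorem}\label{main}
Let $\eta_1,\dots,\eta_k\in\bZ_p^\times$ be such that $\eta_l/\eta_{l'}$ is algebraic and irrational for $l\ne l'$, and let $f_1,\dots,f_k\in\cS$. If $a$ is uniformly distributed in $(\bZ/q\bZ)^\times$, then
$$
\frac1{\sqrt{\log q}}\sum_{l=1}^k\re\{\fr{\eta_la}\}_{f_l}
$$
converges, in law and with all moments, to the centered normal distribution of variance $\sum_l\sigma^2(f_l)$.
\end{theorem}

The $f_l$ may be multiplied by complex scalars, so the theorem says that the $k$ symbols are asymptotically independent complex Gaussians. The points $\fr{\eta_la}$ themselves need not be independent: for the cube roots of unity they add up to zero.

The case $k=1$ was proved on average over the denominator by Petridis and Risager~\cite{PR}; see also~\cite{LS}. For individual denominators it belongs to a conjecture of Mazur and Rubin~\cite{MR}, recently proved by Kim and Lee~\cite{KL}. To our knowledge no case with $k\ge2$ was known. Our approach shares some ingredients with the work of Einsiedler, Mozes, Shah and Shapira~\cite{EMSS} on rational points of a fixed denominator. Its one deep input is Ratner's measure classification~\cite{Ra}, in the form given in~\cite{MS}.

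\subsection{The $\theta$-coefficients}
Let $E/\bQ$ be an elliptic curve with newform $f_E$ and real period $\Om_E$. Put $[x]\defi\re\{x\}_{f_E}/\Om_E$ and $\cC_E\defi\sigma^2(f_E)/\Om_E^2$. For a real abelian field $K$ of conductor $m$ and $\gamma\in\Gal(K/\bQ)$, the \emph{$\theta$-coefficient}\footnote{In~\cite{MR} it is multiplied by a fixed integer $\delta_E$, which we omit.} and its normalization are
$$
c_{K,\gamma}\defi\sum_{a\mapsto\gamma}[a/m],\qquad
\tilde c_{K,\gamma}\defi c_{K,\gamma}\sqrt{\frac{[K:\bQ]}{\varphi(m)\log m}},
$$
where $a$ runs over the preimage of $\gamma$ in $(\bZ/m\bZ)^\times$. The $c_{K,\gamma}$ are the coefficients of the Mazur--Tate element of $E$ over $K$.

Mazur and Rubin~\cite[\S6]{MR} raise the problem of their distribution. They note that randomly chosen summands would make $\tilde c_{K,\gamma}$ normal of variance $2\cC_E$. Their data disagree with this law for fields of small degree and approach it as the degree grows. We prove that it is the true limit for all real fields of $p$-power conductor.

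\begin{theorem}\label{theta}
Let $K_n$ be a real abelian field of conductor $p^n$; for instance, a layer of the cyclotomic $\bZ_p$-extension of $\bQ$. If $\gamma$ is uniformly distributed in $\Gal(K_n/\bQ)$, then $\tilde c_{K_n,\gamma}$ converges, in law and with all moments, to the centered normal distribution of variance $2\cC_E$.
\end{theorem}

In the cyclotomic $\bZ_p$-extension a $\theta$-coefficient reduces to a single symbol only for $p=2,3$, so the results quoted above do not reach any $p\ge5$. We do not treat fields of fixed degree or of prime conductor. Nor do we treat the distribution of the symbols modulo a prime, for which see~\cite{Cusp}.

\subsection{An application}
Let $p$ be odd. The Dirichlet characters of conductor $p^n$ and order $p^{n-1}$ form one Galois orbit $\cO_n$. Let $f_E^{[p]}$ be the cusp form obtained from $f_E$ by deleting the Fourier coefficients of index divisible by $p$.

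\begin{theorem}\label{moment}
As $n\to\infty$,
$$
\frac1{|\cO_n|}\sum_{\chi\in\cO_n}|L(E,\chi,1)|^2\sim2\sigma^2(f_E^{[p]})\log p^n .
$$
\end{theorem}

The first moment over $\cO_n$ is due to Rohrlich~\cite{Ro}. The second moment was known over all primitive characters modulo $p^n$~\cite{BM}, and over $\cO_n$ for Dirichlet $L$-functions~\cite{KMN}.

\section{Outline and initial steps}

\subsection{A basic observation}
For $f=\sum_{m\ge1}c(m)e^{2\pi imz}\in\cS$ let
$$
S_f(z)\defi\re\Big(2\pi i\int_{i\infty}^zf\Big)=\re\sum_{m\ge1}\frac{c(m)}me^{2\pi imz}.
$$
This function is harmonic and $1$-periodic, and $y|\nabla S_f|=2\pi y|f|$ is bounded. Hence
\begin{equation}\label{lip}
|S_f(z)-S_f(z')|\ll d_{\bH}(z,z').
\end{equation}
Write $N=N'p^\nu$ with $p\nmid N'$, and let $f^*\defi-f|W_{N'}$, where $W_{N'}$ is the Atkin--Lehner involution. Then $f^*\in\cS$ and $\sigma^2(f^*)=\sigma^2(f)$. The following classical identity cuts a symbol into two halves.

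\begin{lemma}\label{basic}
For $n\ge\nu$ and $a\in\bZ_p^\times$,
$$
\re\{\fr a\}_f=S_f(\fr a+i/q)+S_{f^*}(\fr{-1/(N'a)}+i/q)+O(1).
$$
\end{lemma}
\begin{proof}
We may take $a\in\bZ$. Choose $b,d\in\bZ$ with $N'ad-bq=1$. The matrix $\left(\begin{smallmatrix}N'a&b\\N'q&N'd\end{smallmatrix}\right)$ represents $W_{N'}$. It maps $i\infty$ to $a/q$ and $z_0\defi-d/q+i/(N'q)$ to $a/q+i/q$. A change of variables gives $\re\{a/q\}_f=S_f(a/q+i/q)+S_{f^*}(z_0)$. Now use~\eqref{lip}.
\end{proof}

A \emph{monomial} is a map $R(a)=ca^e$ on $\bZ_p^\times$, with $c\in\bZ_p^\times$ and $e\in\bZ$ prime to $p$. Let $\bE_a$ be the average over $(\bZ/q\bZ)^\times$. Lemma~\ref{basic} reduces Theorem~\ref{main} to a statement about halves.

\begin{theorem}\label{halves}
Let $R_l(a)=c_la^{e_l}$, $1\le l\le k$, be monomials such that $c_l/c_{l'}$ is algebraic and irrational whenever $l\neq l'$ and $e_l=e_{l'}$. Then for $f_1,\dots,f_k\in\cS$,
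$$
\bE_a\exp\Big(\frac i{\sqrt L}\sum_lS_{f_l}(\fr{R_l(a)}+i/q)\Big)\longrightarrow\exp\Big(-\frac14\sum_l\sigma^2(f_l)\Big).
$$
\end{theorem}

\subsection{A motivating example}
Consider $\bE_aF(\fr a)G(\fr{\eta a})$, where $F,G$ are bounded and nearly constant on intervals much longer than $1/q$. For small $h\in p\bZ$, the permutation $a\mapsto a+h/\eta$ almost fixes the second factor. Averaging over $h$ and applying Cauchy--Schwarz removes $G$ and leaves integrals $\int F(x)\overline{F(x+t)}\,dx$. When $F$ is built from $S_f$, such an integral is governed by the joint distribution of a closed horocycle and its translate by $t$.

A factor $G(\fr{1/a})$ is likewise almost fixed by $a\mapsto a/(1+ha)$. This map does not commute with translations, so removing one factor now creates factors of new kinds. The main difficulty is to make the process stop.

\subsection{The method and the structure of the proof}
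The idea of~\cite{EMSS} is that the primitive rational points of one denominator are permuted by a group generated by unipotent elements. Joint equidistribution then follows from a measure classification, a non-accumulation statement and a disjointness argument. For fractions $a/q$ the group used there is trivial. We work with unipotent elements of $\operatorname{SL}_2(\bZ_p)$, as in the example, and proceed as follows, using classification and non-accumulation in Step~1 in the manner of~\cite{EMSS}.
\begin{enumerate}
\item[Step 1.] Classify the limits of pairs of closed horocycles, and exclude accumulation on Hecke correspondences (\S\ref{s:join}).
\item[Step 2.] Deduce that translates of $S_f$ have independent increments across a thin layer of heights (\S\ref{s:layer}).
\item[Step 3.] Show that such an increment of one half is disjoint from all the other halves (\S\ref{s:disj}). The elements used are congruent to the identity modulo roughly $q^\eps$. They generate a nilpotent group of bounded class modulo $q$, and this is why the process stops.
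\item[Step 4.] Remove the layers one at a time (\S\ref{s:proof}).
\end{enumerate}

Recent work on a single denominator decouples the two halves of a fraction through Kloosterman sums or expansion in $\operatorname{SL}_2(\bZ/q\bZ)$; see~\cite{Sh,Z,KL,Ded}. Such bilinear estimates compare two functions, whereas we need the joint law of $2k$ halves, and we do not use them. The induction in Step~3 is a $p$-adic form of Bergelson's PET induction~\cite{B}. Independence under roots of unity as a tool in Iwasawa theory goes back to Ferrero and Washington~\cite{FW}, and Ratner's theorem entered that subject through Vatsal~\cite{V} and Cornut~\cite{C}.

\subsection{Moment bounds}
If $w$ is real, harmonic and $1$-periodic and $\Psi$ is smooth, then integrating $\Delta\Psi(w)=\Psi''(w)|\nabla w|^2$ over a period gives
\begin{equation}\label{hardy}
(\partial_s^2+\partial_s)\int_0^1\Psi(w(x+ie^{-s}))\,dx=\int_0^1\Psi''(w)\,e^{-2s}|\nabla w|^2\,dx .
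\end{equation}
This identity, and the first bound below, are familiar from Makarov's work on Bloch functions~\cite{Ma}.

\begin{lemma}\label{bounds}
Fix $f\in\cS$, a monomial $R$ and $j\ge1$. For $1/q\le y\le1$,
\begin{align*}
\bE_a|S_f(\fr{R(a)}+iy)|^{2j}&\ll(1+\log(1/y))^j,\\
\bE_a|S_f(\fr{R(a)}+i/q)-S_f(\fr{R(a)}+iy)|^2&\ll1+\log(qy).
\end{align*}
\end{lemma}
\begin{proof}
The fibers of $R$ modulo $q$ have bounded size, and $\varphi(q)\ge q/2$. By~\eqref{lip} it suffices to prove both bounds with $\fr{R(a)}$ replaced by a uniformly distributed $x\in\bR/\bZ$.

Put $M_j(s)=\int S_f(x+ie^{-s})^{2j}dx$. By~\eqref{hardy}, $(e^sM_j')'\ll e^sM_{j-1}$. Induction gives $M_j(s)\ll(1+s)^j$ for $s\ge0$.

The second integral equals $\frac12\sum_m|c(m)/m|^2(e^{-2\pi m/q}-e^{-2\pi my})^2$. As $y|f|$ is bounded, Parseval's identity shows that the sum of $|c(m)/m|^2$ over any dyadic range is $O(1)$. The last factor is $O(\min(m^2y^2,e^{-4\pi m/q}))$, and the bound follows.
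\end{proof}

In \S\S\ref{s:join}--\ref{s:disj}, $n$ runs through an arbitrary infinite set of integers. Heights, shifts, power series and functions on $\bR/\bZ$ depend on $n$, though we suppress it. Their number is fixed, as are the cusp forms. We write $\|t\|$ for the distance from $t$ to $\bZ$.

\section{Joinings of closed horocycles}\label{s:join}

Let $G=\operatorname{PSL}_2(\bR)$, let $\Ga$ be the image of $\Ga_0(N)$, and let $\mathbf m$ be the Haar probability measure on $X\defi\Ga\backslash G$. Put
$$
u(x)\defi\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad \alpha(v)\defi\begin{pmatrix}v^{1/2}&0\\0&v^{-1/2}\end{pmatrix}.
$$
The classification and the non-accumulation we need are both contained in the following case of~\cite[Theorem 1.1]{MS}.

\begin{theorem}[Mozes--Shah]\label{MSthm}
Let $\mu_n$ be probability measures on $X\times X$ that are invariant and ergodic under a unipotent one-parameter subgroup of $G\times G$. Suppose that they converge to a probability measure $\mu$. Then $\supp\mu$ is a single orbit of the stabilizer of $\mu$, and there are $g_n\to e$ in $G\times G$ with $\supp\mu_n\subset(\supp\mu)g_n$ for all large $n$.
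\end{theorem}

The next lemma is a qualitative case of unipotent mixing; compare~\cite{BMi}.

\begin{lemma}\label{pair}
Suppose that $v\to0$ and that $\|jt\|/v\to\infty$ for every integer $j\ge1$. Then the image $\mu_n$ of Lebesgue measure on $\bR/\bZ$ under
$$x\mapsto(\Ga u(x)\alpha(v),\Ga u(x+t)\alpha(v))$$
converges to $\mathbf m\times\mathbf m$.
\end{lemma}
\begin{proof}
The measure $\mu_n$ is the invariant measure on a periodic orbit of $U\defi\{(u(\xi),u(\xi))\}$. Its marginals converge to $\mathbf m$, by the equidistribution of long closed horocycles~\cite{Sa}. So any subsequential limit $\mu$ is a $U$-invariant probability measure with marginals $\mathbf m$. Let $\Lambda$ be its stabilizer.

By Theorem~\ref{MSthm}, $\supp\mu$ is a finite union of closed $\Lambda^\circ$-orbits of finite volume. In view of the marginals, $\Lambda^\circ$ projects onto both factors. If $\mu\ne\mathbf m\times\mathbf m$, then $\Lambda^\circ$ is the graph of an automorphism of $G$. It contains $U$, so this automorphism is conjugation by some $u(c)$. Each of the orbits therefore has the form
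$$
\{(\Ga g,\Ga\beta gu(c)):g\in G\},
$$
and finiteness of the volume means that $\beta$ commensurates $\Ga$. In particular $\Ga\beta\Ga$ is a finite union of cosets $\Ga\beta'$, and is discrete.

Since $\supp\mu_n$ is connected, after passing to a subsequence it lies in the translate by $g_n=(g_n',g_n'')$ of one fixed orbit. The elements $b_n\defi(g_n')^{-1}u(c)g_n''$ are bounded, and for every $x\in\bR$,
$$
\beta_n(x)\defi u(x+t)\alpha(v)b_n^{-1}\alpha(v)^{-1}u(-x)\in\Ga\beta\Ga .
$$
By discreteness, $\beta_n(x)=u(x)\beta_n(0)u(-x)$ does not depend on $x$. Hence $\beta_n(0)=u(\rho_n)$ for some $\rho_n\in\bR$. Then $b_n=u((t-\rho_n)/v)$, so $t-\rho_n=O(v)$.

Each coset $\Ga\beta'$ allows at most one value of $\rho_n$ modulo $1$, so we may assume that $\rho_n\equiv\rho$ is constant modulo $1$. As $u(\rho)$ commensurates $\Ga$, it preserves the set $\bQ\cup\{\infty\}$ of cusps, and so $\rho\in\bQ$. Taking $j$ to be its denominator gives $\|jt\|=O(v)$, a contradiction.
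\end{proof}

\begin{corollary}\label{energy}
Let $v\to0$, and let $t_1,\dots,t_M$ satisfy $\|j(t_l-t_{l'})\|/v\to\infty$ for all $j\ge1$ and $l\ne l'$. Put $w(z)=\sum_lS_{f_l}(z+t_l)$ and $V=\frac14\sum_l\sigma^2(f_l)$. Then
$$
\lim_{Y\to\infty}\limsup_{n}\int_0^1\Big|\frac1Y\int_0^Yv^2|\nabla w(x+\xi v+iv)|^2\,d\xi-V\Big|\,dx=0 .
$$
\end{corollary}
\begin{proof}
For $g=\left(\begin{smallmatrix}*&*\\c&d\end{smallmatrix}\right)$ put $\hat f(\Ga g)=2\pi f(gi)(ci+d)^{-2}$. This is a bounded continuous function on $X$ with $\int\hat f\,d\mathbf m=0$ and $\int|\hat f|^2d\mathbf m=\sigma^2(f)/4$. Moreover,
$$
v^2|\nabla w(x+\xi v+iv)|^2=\Big|\sum_l\hat f_l(\Ga u(x+t_l)\alpha(v)u(\xi))\Big|^2 .
$$
Let $A_Y$ denote the average over time $Y$ for the flow $u(\xi)$ on $X$, or for the diagonal flow on $X\times X$. Expanding the square and applying Lemma~\ref{pair} bounds the upper limit by
$$
\sum_l\big\|A_Y|\hat f_l|^2-\tfrac14\sigma^2(f_l)\big\|_{L^1(\mathbf m)}+\sum_{l\ne l'}\big\|A_Y(\hat f_l\otimes\overline{\hat f_{l'}})\big\|_{L^1(\mathbf m\times\mathbf m)}.
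$$
The horocycle flow is mixing, so both flows are ergodic and this tends to $0$ as $Y\to\infty$.
\end{proof}

\section{A single layer}\label{s:layer}

Fix $\delta>0$, and let $y<y'$ be heights with $y'=q^\delta y\to0$.

\begin{definition}
A continuous $F:\bR/\bZ\to\bC$ with $|F|\le1$ is \emph{slow} if
$$\sup_{\|x-x'\|\le y}|F(x)-F(x')|\to0.$$
Points $t_1,\dots,t_M\in\bR/\bZ$ are \emph{separated} if, for each $j\ge1$ and $l\ne l'$, we have $\|j(t_l-t_{l'})\|>y'$ for all large $n$. We call $F$ \emph{uniform} if
$$
\int_0^1\prod_{l=1}^MF_l(x+t_l)\,dx\to0
$$
along any subsequence on which $t_1,\dots,t_M$ are separated, for every $M\ge1$ and every choice of $F_l\in\{F,\overline F\}$.
\end{definition}

\begin{lemma}\label{layer}
Let $f\in\cS$ and $\kappa=\exp(-\delta\sigma^2(f)/4)$. The function
$$
F(x)\defi\tfrac12\Big(e^{iS_f(x+iy)/\sqrt L}-\kappa\,e^{iS_f(x+iy')/\sqrt L}\Big)
$$
is slow and uniform.
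\end{lemma}
\begin{proof}
Slowness follows from~\eqref{lip}. Conjugating $F$ replaces $f$ by $-f$, so each $F_l$ corresponds to a form $f_l=\pm f$. Given separated $t_1,\dots,t_M$ and $A\subset\{1,\dots,M\}$, put
\begin{align*}
w_A(z)&=\sum_{l\in A}S_{f_l}(z+t_l)+\sum_{l\notin A}S_{f_l}(z+t_l+iy'),\\
\psi_A(s)&=\int_0^1e^{iw_A(x+ie^{-s})/\sqrt L}\,dx .
\end{align*}
Let $s_0=-\log y'$ and $s_1=-\log y=s_0+\delta L$. By~\eqref{lip}, we have $\psi_A(s_0)=\psi_\varnothing(s_0)+o(1)$ and
$$
2^M\int_0^1\prod_lF_l(x+t_l)\,dx=\sum_A(-\kappa)^{M-|A|}\psi_A(s_1)+o(1).
$$
Since $\sum_A(-\kappa)^{M-|A|}\kappa^{|A|}=0$, it suffices to prove that
\begin{equation}\label{decay}
\psi_A(s_1)=\kappa^{|A|}\psi_A(s_0)+o(1).
\end{equation}

Drop the index $A$, and put $V=|A|\sigma^2(f)/4$ and $v=e^{-s}$. As $v|\nabla w|$ is bounded, $\psi'=O(L^{-1/2})$. By~\eqref{hardy},
$$
\psi''+\psi'=-\frac{V\psi+\rho}L,\qquad
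\rho(s)\defi\int_0^1\big(v^2|\nabla w|^2-V\big)e^{iw/\sqrt L}\,dx,
$$
where the integrand is evaluated at $x+iv$. The function $\rho$ is bounded.

We claim that $\rho\to0$ uniformly on $[s_0+\log L,s_1]$. Take any sequence $s$ in this range, so that $v\le y'/L$. The terms with $l\notin A$ contribute $O(1/L)$ to $v\nabla w$, and the terms with $l\in A$ satisfy the hypothesis of Corollary~\ref{energy}. In the integral defining $\rho$, replace $x$ by $x+\xi v$ and average over $0\le\xi\le Y$. The exponential differs from its value at $\xi=0$ by $O(Y/\sqrt L)$. Letting $n\to\infty$ and then $Y\to\infty$, the corollary proves the claim.

The function $\Psi=\psi+\psi'$ satisfies $\Psi'=-V\Psi/L+(V\psi'-\rho)/L$. The absolute value of the last term has integral $o(1)$ over $[s_0,s_1]$. Thus $\Psi(s_1)=e^{-\delta V}\Psi(s_0)+o(1)$, which gives~\eqref{decay}.
\end{proof}

\section{Disjointness}\label{s:disj}

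In this section we fix $0<\eps<1/3$ and $0<\delta<\eps/3$, put $r\defi\lfloor\eps n\rfloor$, and assume that
$$
q^{2\eps-1}\le y,\qquad y'=q^\delta y\le q^{-\eps}.
$$
We also fix an integer $D$ with $Dr\ge n$ for all large $n$. Let $\cR\defi\bZ_p[[T]]$.

\begin{definition}
A \emph{chart} is a series $P\in\cR$ with $P'(0)\in\bZ_p^\times$. Its \emph{slope} $\lam(P)$ is the class of $P'(0)$ modulo $p^r$. Two slopes $\lam,\lam'$ are \emph{unrelated} if there are no integers $j,j'$ with
$$j\lam\equiv j'\lam'\pmod{p^r},\qquad 0<\max(|j|,|j'|)\le q^{2\delta}.$$
A \emph{disc} is a coset $\Om\subset p^r\bZ_p$ of $p^R\bZ_p$, where $R-r$ does not depend on $n$. We write $\bE_\Om$ for the Haar average over $\Om$.
\end{definition}

\begin{theorem}[Disjointness]\label{disj}
Let $P_1,\dots,P_k$ be charts with pairwise unrelated slopes. If $F_1,\dots,F_k$ are slow and $F_1$ is uniform, then
$$
\bE_{p^r\bZ_p}\prod_{l=1}^kF_l(\fr{P_l})\longrightarrow0 .
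$$
\end{theorem}

\subsection{The flow of a chart}
For a chart $Q$ and $\om,\om'\in p^r\bZ_p$ we have
\begin{equation}\label{iso}
Q(\om')-Q(\om)\equiv\lam(Q)(\om'-\om)\pmod{p^r(\om'-\om)} .
\end{equation}
Hence $Q$ is an isometry of $p^r\bZ_p$ onto $Q(0)+p^r\bZ_p$.

Given a chart $P$, let $P_0=P-P(0)$, which has a compositional inverse in $\cR$. For $h\in p^r\bZ$ put $\phi_h\defi P_0^{-1}(P_0+h)$. Then
$$
\phi_h\in T+h\cR,\qquad P\circ\phi_h=P+h .
$$
We call $(\phi_h)$ the \emph{flow} of $P$. On $p^r\bZ_p$, the isometry $P$ conjugates $\phi_h$ to translation by $h$. So $\phi_h$ preserves Haar measure, its orbit closures are the cosets of $h\bZ_p$, and its action on the cosets of $p^R\bZ_p$ depends only on $h$ modulo $p^R$. For any chart $Q$, the series $Q\circ\phi_h$ is a chart with the same slope. Applying~\eqref{iso} to $P$ and to $Q$ gives
\begin{equation}\label{speed}
Q(\phi_h(\om))-Q(\om)\equiv h\lam(Q)/\lam(P)\pmod{hp^r}.
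\end{equation}

For $0\le d\le D$ write $P\sim_dQ$ if $P-Q\in\bZ_p+p^{dr}\cR$. These are nested equivalence relations. Let $d(P,Q)$ be the largest $d\le D$ with $P\sim_dQ$. If $d(P,Q)=D$ then $\fr{P-Q}$ is constant.

\begin{lemma}\label{nil}
If $(\phi_h)$ is the flow of $P$ and $Q\sim_dP$ with $d<D$, then $Q\circ\phi_h\sim_{d+1}Q$.
\end{lemma}
\begin{proof}
Write $Q=P+c+p^{dr}W$. Then $Q\circ\phi_h-Q=h+p^{dr}(W\circ\phi_h-W)$, and $W\circ\phi_h-W\in h\cR$.
\end{proof}

\subsection{Two elementary lemmas}

\begin{lemma}\label{flat}
If $W\in\cR$ and $\fr W$ is constant on some disc, then there is a constant $C$ such that $\fr W$ is constant on every coset of $p^{r+C}\bZ_p$ in $p^r\bZ_p$.
\end{lemma}
\begin{proof}
Let the disc be $\om+p^{r+c}\bZ_p$. Since $Dr\ge n$, there are $w_j\in\bZ_p$ with $W(\om+p^rb)\equiv\sum_{j<D}w_jb^j$ modulo $q$ for all $b\in\bZ_p$. Comparing $b=p^c,2p^c,\dots,(D-1)p^c$ with $b=0$ gives a homogeneous linear system modulo $q$ for $w_1,\dots,w_{D-1}$. Its determinant is a nonzero integer independent of $n$. So $p^Cw_j\equiv0$ modulo $q$ for some constant $C$ and all $j\ge1$.
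\end{proof}

The second lemma is a standard one of Vinogradov type.

\begin{lemma}\label{vino}
Let $H\to\infty$ and $\beta\to0$. If $\|bt\|\le\beta$ for $\gg H$ integers $b\in[0,2H]$, then $\|jt\|\ll\beta/H$ for some positive integer $j=O(1)$.
\end{lemma}
\begin{proof}
Two of the $b$ differ by some $j=O(1)$, and $\tau\defi\|jt\|\le2\beta$. We may assume $\tau>0$. Along a residue class modulo $j$, the points $bt$ advance around the circle in steps of length $\tau$. They cross $[-\beta,\beta]$ at most $2H\tau+2$ times, and each crossing contains at most $4\beta/\tau$ of them. Hence $H\ll H\beta+\beta/\tau$, and so $\tau\ll\beta/H$.
\end{proof}

\subsection{Systems and their weights}
Two charts $P,Q$ are \emph{parallel} on a disc $\Om$ if, along some subsequence, $\fr{P-Q}$ is constant on a disc contained in $\Om$. They are \emph{resonant} on $\Om$ if the subsequence and the smaller disc can be chosen so that the constant $t$ satisfies $\|jt\|\le y'$ for a fixed $j\ge1$.

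Parallel charts have equal slopes along the subsequence in question. This follows from~\eqref{iso} with $\om'=\om+p^R$ in the smaller disc, since $R+r\le n$ for large $n$.

Suppose that Theorem~\ref{disj} fails. A \emph{system} consists of a subsequence, a disc $\Om$, and a finite list of pairs $(Q_l,G_l)$ of charts and functions, with one marked entry $(Q_*,G_*)$, such that:
\begin{enumerate}
\item[(S1)] for each $l$ there is $l'$ with $\lam(Q_l)=\lam(P_{l'})$ and $G_l\in\{F_{l'},\overline{F_{l'}}\}$, and $l'=1$ for the marked entry;
\item[(S2)] the charts of two different entries are never resonant on $\Om$;
\item[(S3)] $\liminf\big|\bE_\Om\prod_lG_l(\fr{Q_l})\big|>0$.
\end{enumerate}
Unrelated slopes are distinct, so the original list gives a system. By passing to a subsequence, we always assume that the relations $\sim_d$ among the charts under discussion do not depend on $n$.

A \emph{pivot} is a chart $P$ of the list for which $d(P,Q_*)$ is minimal. Its \emph{weight} is $(w_0,\dots,w_{D-1})$, where $w_d$ is the number of $\sim_{d+1}$-classes among the charts $Q$ of the list with $d(P,Q)=d$. Weights are well ordered lexicographically.

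\begin{lemma}\label{pet}
Let $P$ be a pivot of a system. Suppose that a second system has the same marked chart, and that each of its charts $Q'$ satisfies $Q'\sim_{d+1}Q$ for some chart $Q$ of the first system with $d=d(P,Q)<D$. Then the second system has a pivot of smaller weight than $P$.
\end{lemma}
\begin{proof}
In the hypothesis we have $d(P,Q')=d$. So the new charts with $d(P,Q')=d$ occupy at most $w_d$ classes for $\sim_{d+1}$.

Let $d_0=d(P,Q_*)$, and let $d_1<D$ be the maximum of $d(P,Q')$ over the new list. All old charts, and hence all new ones, lie in one $\sim_{d_0}$-class. There is a new pivot $P'$ with $d(P,P')=d_1$. Indeed, if $d_1=d_0$ any pivot will do. If $d_1>d_0$, any new chart $P'$ with $d(P,P')=d_1$ has $d(P',Q_*)=d_0$ and so is a pivot.

For $d<d_1$ the conditions $d(P',Q')=d$ and $d(P,Q')=d$ are equivalent, so $w_d'\le w_d$. If $d(P',Q')=d_1$ then $d(P,Q')=d_1$, and $Q'$ is not in the $\sim_{d_1+1}$-class of $P'$. So $w'_{d_1}<w_{d_1}$.
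\end{proof}

\subsection{Proof of Theorem~\ref{disj}}
Choose a system and a pivot $P$ of least possible weight. Let $\Om$ be a coset of $p^R\bZ_p$. We reach a contradiction in each of three cases.

\medskip\noindent\underline{Case 1: $d(P,Q_*)=D$.}
Then $\fr{Q_l}=\fr{Q_*}+t_l$ for constants $t_l$, and these are separated by (S2). All slopes equal $\lam(P_1)$, so $G_l\in\{F_1,\overline{F_1}\}$ by (S1). On $\Om$, the point $\fr{Q_*}$ is uniformly distributed over a coset of $(p^R/q)\bZ$ in $\bR/\bZ$, and $p^R/q\le y$ for large $n$. As $F_1$ is slow, the average in (S3) equals $\int_0^1\prod_lG_l(x+t_l)\,dx+o(1)$. This tends to $0$ because $F_1$ is uniform.

\medskip\noindent\underline{Case 2: $d(P,Q_*)<D$, and $P$ is parallel on $\Om$ to a chart $Q$}
\underline{of the list with $d(P,Q)<D$.}
Pass to the relevant subsequence. By Lemma~\ref{flat}, $\Om$ splits into boundedly many discs on each of which $\fr{P-Q}$ is constant. For each $n$ choose one on which the average in (S3) is at least as large in absolute value as on $\Om$.

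On this disc every chart $Q_l\sim_DP$ agrees modulo $q$ with $Q+c_l$ for some constant $c_l$. Replace $Q_l$ by $Q+c_l$. Neither the slopes nor the values modulo $q$ on the new disc change, so we obtain a system. By Lemma~\ref{pet} this contradicts minimality.

\medskip\noindent\underline{Case 3: neither of the above.}
Let $(\phi_h)$ be the flow of $P$. Put $H=\lfloor qy/p^R\rfloor$, which tends to infinity, and write $\phi^m\defi\phi_{mp^R}$. Factor the product in (S3) as $AB$, where $A$ collects the entries with $Q_l\sim_DP$. The marked entry belongs to $B$.

The maps $\phi^m$ preserve $\Om$. By slowness, $A\circ\phi^m=A+o(1)$ uniformly for $|m|\le H$. Therefore
$$\bE_\Om AB=\bE_\Om\Big(A\cdot\frac1H\sum_{m=1}^HB\circ\phi^m\Big)+o(1),$$
and Cauchy--Schwarz gives
$$
|\bE_\Om AB|^2\le\frac1H\sum_{|m|<H}\big|\bE_\Om\,B\cdot\overline{B\circ\phi^m}\big|+o(1).
$$
Hence there is $c>0$ such that
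\begin{equation}\label{vdc}
\big|\bE_\Om\,B\cdot\overline{B\circ\phi^m}\big|\ge c\quad\text{for at least $cH$ integers $|m|<H$.}
\end{equation}
For such $m$, consider the list of all $(Q_l,G_l)$ and $(Q_l\circ\phi^m,\overline{G_l})$ with $d(P,Q_l)<D$. It satisfies (S1) and (S3), and by Lemma~\ref{nil} its charts satisfy the condition of Lemma~\ref{pet}. It remains to choose $m$ so that (S2) holds.

Two entries of the same kind are not resonant, since $\phi^m$ is an isometry of $\Om$. Call $m$ \emph{$C$-bad} if there are charts $Q,Q'$ occurring in $B$, possibly equal, a coset $\Om'\subset\Om$ of $p^{R+C}\bZ_p$, and $1\le j\le C$, such that $\fr{Q\circ\phi^m-Q'}$ takes a constant value $t_m$ on $\Om'$ and $\|jt_m\|\le y'$. We claim:
\begin{equation}\label{few}
\text{for each fixed $C$, the number of $C$-bad $|m|<H$ is $o(H)$.}
\end{equation}
Given this, the same holds for some $C_n\to\infty$. Choosing $m$ in~\eqref{vdc} that is not $C_n$-bad gives (S2), and contradicts minimality.

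Suppose that~\eqref{few} fails along a subsequence. By the pigeonhole principle there is a set $\cM$ of $\gg H$ bad integers that share $Q,Q',\Om',j$ and their class modulo $p^C$. The disc $\Om''=\phi^m(\Om')$ is the same for all $m\in\cM$. Two elements of $\cM$ differ by a positive integer $m_0=O(1)$. Then $\phi^{m_0}$ preserves $\Om''$, and $\fr{Q\circ\phi^{m_0}-Q}$ takes a constant value $t$ there. Iterating,
\begin{equation}\label{linear}
\fr{Q\circ\phi^{bm_0}-Q}=bt\quad\text{on $\Om''$, for all }b\in\bZ .
\end{equation}
If $m$ and $m+bm_0$ lie in $\cM$, then $bt=t_{m+bm_0}-t_m$, so $\|bjt\|\le2y'$. Some class modulo $m_0$ contains $\gg H$ elements of $\cM$. Lemma~\ref{vino} thus gives $j'=O(1)$ with $\|j'jt\|\ll y'/H$.

Put $m_1=j'jm_0$, which we may assume is independent of $n$. By~\eqref{linear}, on $\Om''$ the function $Q\circ\phi^{m_1}-Q$ is congruent modulo $q$ to an integer $w$ with
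$$
|w|\ll qy'/H\ll p^Rq^\delta .
$$
Since $R+r\le n$, it follows from~\eqref{speed} that $w=p^Rw_1$, where
$$
w_1\lam(P)\equiv m_1\lam(Q)\pmod{p^r},\qquad|w_1|\ll q^\delta .
$$
So the slopes of $P$ and $Q$ are not unrelated, and by (S1) they are equal. Then $w_1\equiv m_1$ modulo $p^r$, which forces $w_1=m_1$.

As $P\circ\phi^{m_1}-P=m_1p^R$ as well, the function $\fr{Q-P}$ is invariant under $\phi^{m_1}$ on $\Om''$. It is therefore constant on a coset of $m_1p^R\bZ_p$. Thus $Q$ is parallel to $P$ on $\Om$, which was excluded. This proves~\eqref{few} and the theorem.\qed

\section{Proof of Theorem~\ref{main}}\label{s:proof}

We first prove Theorem~\ref{halves}. Fix $0<\eps<1/3$ and let $r=\lfloor\eps n\rfloor$. For a large integer $J$ put
$$
\delta=(1-3\eps)/J,\qquad y_j=q^{-1+2\eps+j\delta}\quad(0\le j\le J).
$$

\subsection{The slopes}
For a unit $a_0$ the series $P_l(T)=R_l(a_0+T)$ is a chart, of slope $\lam_l=e_lc_la_0^{e_l-1}$. Call the class of $a_0$ modulo $p^r$ \emph{good} if these slopes are pairwise unrelated. We claim that for $J$ large enough all but $o(p^r)$ unit classes are good.

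Suppose that $j\lam_l\equiv j'\lam_{l'}$ modulo $p^r$ with $l\neq l'$ and $0<\max(|j|,|j'|)\le q^{2\delta}<p^r$. Then both $j$ and $j'$ are nonzero.

If $e_l=e_{l'}$, then $\lam_l/\lam_{l'}=c_l/c_{l'}$ is algebraic of some degree $d\ge2$. Its homogenized minimal polynomial over $\bZ$ takes at $(j',j)$ a nonzero integer value divisible by $p^r$. So $p^r\ll q^{2\delta d}$, which is false for large $n$ once $2\delta d<\eps$.

If $e_l\ne e_{l'}$, the congruence determines $a_0^{e_l-e_{l'}}$ modulo $p^r/\gcd(j,p^r)$. This leaves $O(|j|)$ classes $a_0$ for each pair $(j,j')$, and $O(q^{6\delta})$ in total. That is $o(p^r)$ once $6\delta<\eps$. The claim follows, and we fix $J$ accordingly.

\subsection{Removing the layers}
For $\mathbf j=(j_1,\dots,j_k)\in\{0,\dots,J\}^k$ put
$$
\Phi(\mathbf j)\defi\bE_a\prod_l\exp\big(iS_{f_l}(\fr{R_l(a)}+iy_{j_l})/\sqrt L\big).
$$
Suppose that a smallest coordinate $j_l$ of $\mathbf j$ is less than $J$, and let $\mathbf j'$ be obtained by increasing it by one. We claim that
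\begin{equation}\label{peel}
\Phi(\mathbf j)=e^{-\delta\sigma^2(f_l)/4}\,\Phi(\mathbf j')+o(1).
\end{equation}

Take $y=y_{j_l}$ and $y'=y_{j_l+1}$. Then $\Phi(\mathbf j)-e^{-\delta\sigma^2(f_l)/4}\Phi(\mathbf j')$ is twice the average of a product whose $l$-th factor is the function of Lemma~\ref{layer}. The other factors are slow by~\eqref{lip}, because their heights are at least $y$. By Theorem~\ref{disj}, the average over a good class tends to $0$. The convergence is uniform in the class, since the theorem allows an arbitrary sequence of charts. The remaining classes contribute $o(1)$, and~\eqref{peel} follows.

Applying~\eqref{peel} $kJ$ times gives
$$
\Phi(0,\dots,0)=\exp\Big(-\frac{1-3\eps}4\sum_l\sigma^2(f_l)\Big)\Phi(J,\dots,J)+o(1).
$$
By Lemma~\ref{bounds}, $\Phi(J,\dots,J)=1+O(\sqrt\eps)+o(1)$, and $\Phi(0,\dots,0)$ differs from the average in Theorem~\ref{halves} by $O(\sqrt\eps)+o(1)$. The constants in $O(\sqrt\eps)$ do not depend on $\eps$ or $J$. Letting $\eps\to0$ proves Theorem~\ref{halves}.

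\subsection{Conclusion}
For $\tau\in\bR$, apply Theorem~\ref{halves} to the $2k$ monomials $\eta_la$ and $-(N'\eta_l)^{-1}a^{-1}$, with the forms $\tau f_l$ and $\tau f_l^*$. Two of these monomials with the same exponent have an algebraic irrational ratio. By Lemma~\ref{basic}, the characteristic function of the variable in Theorem~\ref{main} converges to $\exp(-\frac{\tau^2}2\sum_l\sigma^2(f_l))$. This is convergence in law. By Lemmas~\ref{basic} and~\ref{bounds} every moment stays bounded, so all moments converge as well.\qed

\section{A strengthening of Theorem~\ref{main}}

The last argument used only the exponents $\pm1$ in Theorem~\ref{halves}. Applied to the monomials $\eta_la^{e_l}$ and $-(N'\eta_l)^{-1}a^{-e_l}$, it proves the following.

\begin{theorem}\label{strong}
Let $e_1,\dots,e_k$ be positive integers prime to $p$. Let $\eta_1,\dots,\eta_k\in\bZ_p^\times$ be such that $\eta_l/\eta_{l'}$ is algebraic and irrational whenever $l\ne l'$ and $e_l=e_{l'}$. Then the conclusion of Theorem~\ref{main} holds with $\eta_la^{e_l}$ in place of $\eta_la$.
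\end{theorem}

\section{Proofs of Theorems~\ref{theta} and~\ref{moment}}

\begin{proof}[Proof of Theorem~\ref{theta}]
Let $n\ge3$, and let $\Delta<(\bZ/q\bZ)^\times$ be the subgroup fixing $K_n$. It contains $-1$ because $K_n$ is real. It does not contain $1+q/p$ because the conductor is $q$. So $\Delta$ is the reduction of a group of roots of unity in $\bZ_p$. There are finitely many such groups, and we may assume that it does not depend on $n$.

Let $\eta_1,\dots,\eta_k$ represent $\Delta/\{\pm1\}$. Their ratios are roots of unity other than $\pm1$, hence algebraic and irrational. As $f_E$ has real coefficients, $[-x]=[x]$. So if $a$ maps to $\gamma$, then
$$
c_{K_n,\gamma}=2\sum_{l=1}^k[\fr{\eta_la}].
$$
By Theorem~\ref{main}, $c_{K_n,\gamma}/\sqrt L$ converges to the normal law of variance $4k\,\cC_E$. It remains to divide by $\sqrt{\varphi(q)/[K_n:\bQ]}=\sqrt{2k}$.
\end{proof}

With Theorem~\ref{strong} in place of Theorem~\ref{main}, the same proof shows that the $\tilde c_{K_n,\gamma^e}$, for finitely many distinct positive $e$ prime to $p$, are asymptotically independent. This is in line with hypothesis (H2) of~\cite{MR} on correlations between $\theta$-coefficients.

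\begin{proof}[Proof of Theorem~\ref{moment}]
Let $f=f_E^{[p]}$. This is a cusp form with real coefficients for $\Ga_0(N_Ep^2)$, where $N_E$ is the conductor of $E$, and $f(z)=f_E(z)-\frac1p\sum_{j\bmod p}f_E(z+j/p)$. Hence for $n\ge2$ the function $a\mapsto\{a/q\}_f$ on $(\bZ/q\bZ)^\times$ is the projection of $a\mapsto\{a/q\}_{f_E}$ to the span of the primitive characters.

Let $\Sigma$ be the quotient of $(\bZ/q\bZ)^\times$ by the $(p-1)$-st roots of unity. It has order $p^{n-1}$, its characters are even, and its primitive characters form $\cO_n$. For $\gamma\in\Sigma$ put $c(\gamma)=\sum_{a\mapsto\gamma}\re\{a/q\}_f$. By the Birch--Stevens formula~\cite[\S2]{MR},
$$
\sum_{\gamma\in\Sigma}\chi(\gamma)c(\gamma)=\tau(\chi)L(E,\bar\chi,1)\qquad(\chi\in\cO_n),
$$
where the Gauss sum $\tau(\chi)$ has absolute value $\sqrt q$. For the other characters of $\Sigma$ the sum vanishes. Parseval's identity and the convergence of the second moment in Theorem~\ref{main} give
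$$
q\sum_{\chi\in\cO_n}|L(E,\chi,1)|^2=p^{n-1}\sum_{\gamma\in\Sigma}c(\gamma)^2\sim p^{2n-2}\cdot2(p-1)\sigma^2(f)\log q .
$$
Since $|\cO_n|=(p-1)p^{n-2}$, the theorem follows.
\end{proof}

\begin{thebibliography}{EMSS}

\bibitem[B]{B} V.~Bergelson, \emph{Weakly mixing PET}, Ergodic Theory Dynam. Systems \textbf{7} (1987), 337--349.

\bibitem[BMi]{BMi} V.~Blomer and Ph.~Michel, \emph{The unipotent mixing conjecture}, J. Anal. Math. \textbf{151} (2023).

\bibitem[BM]{BM} V.~Blomer and D.~Mili\'cevi\'c, \emph{The second moment of twisted modular $L$-functions}, Geom. Funct. Anal. \textbf{25} (2015), 453--516.

\bibitem[C]{C} C.~Cornut, \emph{Mazur's conjecture on higher Heegner points}, Invent. Math. \textbf{148} (2002), 495--523.

\bibitem[Cusp]{Cusp} \emph{Cusp distribution and $\ell$-divisibility of cyclotomic $L$-values}, preprint (2026), arXiv:2612.21606.

\bibitem[Ded]{Ded} \emph{The Cauchy distribution of fixed-denominator Dedekind sums}, preprint (2026), arXiv:2612.39726.

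\bibitem[EMSS]{EMSS} M.~Einsiedler, S.~Mozes, N.~Shah and U.~Shapira, \emph{Equidistribution of primitive rational points on expanding horospheres}, Compos. Math. \textbf{152} (2016), 667--692.

\bibitem[FW]{FW} B.~Ferrero and L.~Washington, \emph{The Iwasawa invariant $\mu_p$ vanishes for abelian number fields}, Ann. of Math. \textbf{109} (1979), 377--395.

\bibitem[KMN]{KMN} R.~Khan, D.~Mili\'cevi\'c and H.~Ngo, \emph{Non-vanishing of Dirichlet $L$-functions in Galois orbits}, Int. Math. Res. Not. (2016).

\bibitem[KL]{KL} Kim and Lee, \emph{Fixed denominator central limit theorems}, preprint (2026), arXiv:2612.32020.

\bibitem[LS]{LS} J.~Lee and H.-S.~Sun, \emph{Dynamics of continued fractions and distribution of modular symbols}, J. Eur. Math. Soc.

\bibitem[Ma]{Ma} N.~Makarov, \emph{On the distortion of boundary sets under conformal mappings}, Proc. London Math. Soc. \textbf{51} (1985), 369--384.

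\bibitem[MR]{MR} B.~Mazur and K.~Rubin, \emph{Arithmetic conjectures suggested by the statistical behavior of modular symbols}, Exp. Math. \textbf{32} (2023); section numbers refer to arXiv:1910.12798.

\bibitem[MS]{MS} S.~Mozes and N.~Shah, \emph{On the space of ergodic invariant measures of unipotent flows}, Ergodic Theory Dynam. Systems \textbf{15} (1995), 149--159.

\bibitem[PR]{PR} Y.~Petridis and M.~Risager, \emph{Arithmetic statistics of modular symbols}, Invent. Math. \textbf{212} (2018), 997--1053.

\bibitem[Ra]{Ra} M.~Ratner, \emph{On Raghunathan's measure conjecture}, Ann. of Math. \textbf{134} (1991), 545--607.

\bibitem[Ro]{Ro} D.~Rohrlich, \emph{On $L$-functions of elliptic curves and cyclotomic towers}, Invent. Math. \textbf{75} (1984), 409--423.

\bibitem[Sa]{Sa} P.~Sarnak, \emph{Asymptotic behavior of periodic orbits of the horocycle flow and Eisenstein series}, Comm. Pure Appl. Math. \textbf{34} (1981), 719--739.

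\bibitem[Sh]{Sh} I.~Shkredov, \emph{On some results of Korobov and Larcher and Zaremba's conjecture}, preprint (2026), arXiv:2603.14116.

\bibitem[V]{V} V.~Vatsal, \emph{Uniform distribution of Heegner points}, Invent. Math. \textbf{148} (2002), 1--46.

\bibitem[Z]{Z} X.~Zhang, \emph{Expansion in $\operatorname{SL}_2(\bZ/q\bZ)$ and Zaremba's conjecture}, preprint (2026), arXiv:2605.02518.

\end{thebibliography}

\end{document}
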